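# Zilber's dichotomy for all regular types in partial differential and differential-difference fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that in $\mathrm{DCF}_{0,m}$ and in $\mathrm{DCF}_{0,m}A$ every regular type, of any rank and dimension, is locally modular or nonorthogonal to a generic type of an explicit definable field. This was known for minimal types. For general regular types, the known conclusion gave only a subgroup of the additive group. The main new tool is a rigidity theorem for tensor products of modules over rings of differential-difference operators.

## 1. Introduction

Let $\mathbb U$ be a monster model either of $\mathrm{DCF}_{0,m}$, with commuting derivations $\Delta=\{\delta_1,\dots,\delta_m\}$ (the *differential case*), or of $\mathrm{DCF}_{0,m}A$, which also has an automorphism $\sigma$ commuting with $\Delta$ (the *$\sigma$-case*). We write $\downarrow$ for independence. Types are over algebraically closed sets.

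A nonalgebraic type $p$ is *regular* if it is orthogonal to all its forking extensions. Let $\mathrm{cl}_p(A)$ be the set of $c$ such that $p$ is orthogonal to every extension of $\mathrm{tp}(c/A)$. Then $p$ is *locally modular* if
$$a\downarrow_{\mathrm{cl}_p(Aa)\cap \mathrm{cl}_p(Ab)}b$$
for all $A$ containing the domain of $p$ and all finite tuples $a,b$ of realisations of $p$. See [1, §2] and [11, §3.5], and [8, Ch. 7] for the stable case.

### Previous results

* León Sánchez [4, Theorem G] proved that a *finite-dimensional* type of SU-rank one in $\mathrm{DCF}_{0,m}A$ is one-based or almost internal to $\mathbb U^\Delta\cap\mathrm{Fix}(\sigma)$. He used the jet space method of Pillay and Ziegler [9].
* For types of rank one, finite-dimensionality was removed by Bustamante Medina [1] in the $\sigma$-case and by León Sánchez [5] in the differential case. Infinite-dimensional minimal types do exist in $\mathrm{DCF}_{0,2}$; see Kowalski [3].
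* For arbitrary regular types, the best result I know is due to Moosa, Pillay and Scanlon [7]. In $\mathrm{DCF}_{0,m}$, a regular type that is not locally modular is nonorthogonal to the regular generic type of a definable *subgroup of the additive group*. The version with $\sigma$ is in [1].

The last result leaves open whether a field must be present. Additive subgroups can have locally modular generic types, as Süer showed for the heat equation and its quotients [10].

### New results

Call a $\mathbb U$-subspace $E\subseteq\mathbb U\Delta=\bigoplus_i\mathbb U\delta_i$ *involutive* if it is closed under the Lie bracket. Put $t=m-\dim E$ and
$$C_E=\{x\in\mathbb U:\eta x=0\text{ for all }\eta\in E\}.$$
The *standard fields* and their *levels* are as follows.

| Case | Standard field | Level |
|---|---|---|
| differential | $C_E$ | $2t$ |
| $\sigma$ | $C_E$ | $2t+1$ |
| $\sigma$, when the orbit $\{\sigma^kE\sigma^{-k}\}_k$ has finite size $n$ | $C_E\cap \mathrm{Fix}(\sigma^n)$ | $2t$ |

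Such a field is *defined over $A$* if $E$ has a basis with coefficients in $A$. Its generic types are regular (Lemma 5.1).

**Theorem A.** *In $\mathrm{DCF}_{0,m}$ and in every completion of $\mathrm{DCF}_{0,m}A$, every regular type is locally modular or nonorthogonal to a generic type of a standard field.*

This removes both the rank hypothesis and the dimension hypothesis from [4, Theorem G]. It also replaces the additive groups of [7] and [1] by fields. For example, in $\mathrm{DCF}_{0,1}A$ there are only four standard fields.

Theorem A follows from a result on arbitrary types. In §5 we attach a level $\ell(a/K)$ to each type. For nonalgebraic types in the differential case, it is twice the differential type.

Say that $c$ is *$d$-internal over $A$* if $c\in\mathrm{acl}(A'f_1\dots f_r)$ for some $A'\supseteq A$ with $c\downarrow_AA'$ and some elements $f_i$ of standard fields of level $d$ defined over $A'$. A *closed field* is a small set $K=\mathrm{acl}(K)$.

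**Theorem B.** *Let $d\ge0$, let $K\subseteq L$ be closed fields, and let $a$ be a finite tuple with $\ell(a/K)\le d$. Suppose that no element of $\mathrm{acl}(La)\setminus L$ has level $<d$ over $L$. Then there is a chain*
$$\mathrm{acl}(Ka)=A_0\subseteq\dots\subseteq A_r=\mathrm{acl}(Ka,\mathrm{Cb}(a/L)),\qquad A_{i+1}=\mathrm{acl}(A_ic_i),$$
*in which each $c_i$ has level $<d$ over $A_i$ or is $d$-internal over $A_i$.*

Theorem B gives analysability rather than internality. It is new for $d>0$. For $d=0$, internality is known [4, 5, 9].

In §7 we deduce a classification, up to nonorthogonality, of the regular types of $\mathrm{DCF}_{0,m}$ that are not locally modular. We also show that scalar evolution equations of order at least two, such as KdV, have locally modular generic types.

### Method

We linearise forking by Kähler differentials, viewed as modules over a ring of operators as in Johnson [13]. A submodule that varies with parameters produces a small submodule of a tensor product. Theorem 4.2 shows that this forces a standard field to appear.

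Linearisation in this context comes from [9] and [7]. The idea of minimising the differential type within a nonorthogonality class is from [7]. The norms in §3 are an elementary form of algebraic microlocalisation. Beyond standard algebra and model theory, the only external input is Gabber's involutivity theorem [2].

## 2. Modules

Let $D=\mathbb U[\Delta]$ be the ring of linear differential operators. Put $R=D$ in the differential case and $R=D[\sigma^{\pm1}]$ in the $\sigma$-case. These rings are Noetherian.

Modules are left modules, and "f.g." means finitely generated. Unmarked tensor products are over $\mathbb U$, with
$$\delta(x\otimes y)=\delta x\otimes y+x\otimes\delta y,\qquad \sigma(x\otimes y)=\sigma x\otimes\sigma y .$$
In the $\sigma$-case $(\mathbb U,\Delta)$ is differentially closed, so this section also applies to $D$ in place of $R$.

### Dimension and level

The order filtration gives $\mathrm{gr}\,D=\mathbb U[\xi_1,\dots,\xi_m]$. For a f.g. $D$-module $M$, the characteristic variety $\mathrm{Ch}(M)\subseteq\mathbb U^m$ is the support of $\mathrm{gr}\,M$ for any good filtration. Its dimension, $\dim M$, is the degree of the Hilbert polynomial. We put $\dim 0=-1$.

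On modules of dimension $\le t$, the multiplicity $e_t(M)\in\mathbb N$ is additive in exact sequences, and it vanishes exactly when $\dim M<t$. Extend $\dim$ and $e_t$ to arbitrary $D$-modules by taking suprema over f.g. submodules. Additivity persists, with $\infty$ allowed as a value.

For a nonzero f.g. $R$-module $M$ of dimension $t$ over $D$, define its *level* by
$$\ell(M)=2t\ \text{ if }e_t(M)<\infty,\qquad \ell(M)=2t+1\ \text{ otherwise}.$$
Put $\ell(0)=-1$, and $\ell(x)=\ell(Rx)$ for an element $x$. For $N\subseteq M$ we have $\ell(M)=\max(\ell(N),\ell(M/N))$.

For each $d\ge0$ there is a function $\mu_d$ from f.g. modules of level $\le d$ to $\mathbb N$ which is positive exactly in level $d$ and satisfies
$$\mu_d(M)\ge\mu_d(N)+\mu_d(M/N).\tag{1}$$
For $d=2t$, take $\mu_d=e_t$.

For $d=2t+1$ in the $\sigma$-case, choose a f.g. $D$-submodule $M_1$ generating $M$ over $R$, and put $M_k=\sum_{0\le i<k}\sigma^iM_1$. The integers $e_t(M_{k+1}/M_k)$ are nonincreasing, since $\sigma$ maps each quotient onto the next. Let $\mu_d(M)=\lim_k e_t(M_k)/k$ be their eventual value. Every f.g. $D$-submodule lies in a $\sigma$-translate of some $M_k$. Hence $\mu_d(M)$ is independent of $M_1$, and vanishes exactly when $e_t(M)<\infty$. Choosing $M_1$ to contain generators of $N$ gives (1).

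We use the following terms.

* A module is *$d$-pure* if it has no nonzero element of level $<d$.
* A submodule $N\subseteq M$ is *$d$-saturated* if $M/N$ is $d$-pure. The *$d$-saturation* of $N$ is the set of elements whose image in $M/N$ has level $<d$. It is a $d$-saturated submodule.
* A nonzero f.g. module is *critical* if all its proper quotients have smaller level.

**Lemma 2.1.**

1. *Every nonzero module has a critical submodule.*
2. *Nonzero submodules of a critical module are critical of the same level, and any two of them meet nontrivially. A nonzero map from a critical module of level $\le d$ to a $d$-pure module is injective.*
3. *If $Y$ is f.g. and $d$-pure, $S\subseteq Y$ is critical, and $\ell(Y/S)<d$, then $Y$ is critical.*
4. *A f.g. $d$-pure module has a finite filtration with critical factors of level $\ge d$.*
5. *The $d$-saturated submodules of a f.g. module of level $\le d$ satisfy the descending chain condition.*
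6. *In a critical module of level $2t$ or $2t+1$, every nonzero $D$-submodule has dimension $t$.*

*Proof.* For 1, take a nonzero f.g. submodule of least level $d$ and then of least $\mu_d$, and apply (1). Part 2 follows from the formula for the level of an extension.

For 3, a nonzero $Y'\subseteq Y$ cannot embed in $Y/S$. So it meets $S$, and $\ell(Y/Y')<\ell(S)$. For 4, start with the $d$-saturation of a critical submodule, pass to the quotient, and repeat.

For 5, each strict step of a chain has a quotient of level $d$, so it lowers $\mu_d$. For 6, the elements $y$ with $\dim Dy<t$ form an $R$-submodule of level $<2t$, which is zero by 2. ∎

### Invariant vectors

To each standard field $F$ corresponds a *system* $\Gamma$, namely $E$ or $E\cup\{\sigma^n\}$, to which we assign the same level. Let $M^\Gamma$ be the set of vectors of $M$ killed by $E$ and, for the second kind of system, fixed by $\sigma^n$. Thus $F=\mathbb U^\Gamma$.

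**Lemma 2.2.**

1. *If $0\ne z\in X\otimes Y$, there are nonzero $R$-linear maps $Rz\to X$ and $Rz\to Y$.*
2. *A finite-dimensional $\Gamma$-stable subspace $W$ of an $R$-module $M$ has a basis in $M^\Gamma$.*

*Proof.* Let $M$ be f.g. and $0\ne v\in M$. The operators extend to the fraction field of $\mathrm{Sym}_{\mathbb U}M$. Since $M$ is finitely presented and $\mathbb U$ is existentially closed, there is an $R$-linear $f:M\to\mathbb U$ with $f(v)\neq0$.

For 1, we may assume $X$ and $Y$ are f.g. Write $z=\sum x_i\otimes y_i$ with the $y_i$ linearly independent and $x_1\neq 0$. Apply $f\otimes1$, where $f(x_1)\ne0$. The other map is obtained symmetrically.

For 2, we may assume $M=RW$. The restrictions of the maps $f$ span $W^*$. A basis of $W^*$ chosen among them gives a $\Gamma$-equivariant isomorphism $W\to\mathbb U^k$. Pull back the standard basis. ∎

Call a $D$-module *$E$-finite* if it is a union of finite-dimensional $E$-stable subspaces. Let $E^\perp\subseteq\mathbb U^m$ be the common zero set of the symbols of $E$.

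In an $E$-finite module, for each $\eta\in E$, every vector is killed by a monic polynomial in $\eta$ over $\mathbb U$. So a f.g. $E$-finite module has characteristic variety contained in $E^\perp$.

## 3. Growth under one operator

Fix $t\le m$. Let $D_0=\mathbb U[\delta_1,\dots,\delta_t]$ and let $Q$ be its skew field of fractions. The order extends to a degree function $\deg$ on $Q$. The associated graded ring $\mathbb K$ is the span of the homogeneous rational functions in $\mathbb U(\xi)$, where $\xi=(\xi_1,\dots,\xi_t)$. Its nonzero homogeneous elements are units, so graded $\mathbb K$-modules are free.

A *norm* on a finite-dimensional $Q$-space $\mathcal X$ is a map $\nu:\mathcal X\to\varepsilon\mathbb Z\cup\{-\infty\}$, for some $\varepsilon$ with $1/\varepsilon\in\mathbb N$, such that
$$\nu(x+y)\le\max(\nu (x),\nu (y)),\qquad \nu(qx)=\deg q+\nu(x),\qquad \nu(x)=-\infty\iff x=0.$$
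A *basis norm* has the form $\nu(\sum q_ie_i)=\max_i(\deg q_i+w_i)$, for a basis $(e_i)$ and rational weights $w_i$. We use two elementary facts.

**(N1)** *A f.g. $D_0$-submodule meets each ball $\{\nu\le r\}$ of a basis norm in a finite-dimensional $\mathbb U$-space.* Clearing right denominators puts the submodule inside $\bigoplus D_0e_i$ for some basis $(e_i)$. Any two basis norms differ by a bounded amount, so the assertion follows.

**(N2)** *Norms on $\mathcal X$ and $\mathcal Y$ induce a separated filtration on $\mathcal X\otimes\mathcal Y$, with associated graded space*
$$G=\mathrm{gr}\,\mathcal X\otimes\mathrm{gr}\,\mathcal Y.$$
This is checked on finite-dimensional $\mathbb U$-subspaces, using bases adapted to the filtrations. We use primes for the variables of the second factor. Then $G$ is free over the domain $\mathbb K\otimes\mathbb K'\subseteq\mathbb U(\xi,\xi')$, and $\delta_i$ induces multiplication by $\xi_i+\xi_i'$.

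Let $T$ be either $\sigma$ or a derivation in $\delta_j+\sum_{i\le t}\mathbb U\delta_i$, where $j>t$. A *$T$-space* is a module over the skew polynomial ring $Q[T]$ which is finite-dimensional over $Q$. If $T=\sigma$, we require $T$ to act bijectively. If $T$ is a derivation, then $\deg[T,q]\le\deg q$ for all $q\in Q$.

**Proposition 3.1.** *Let $\mathcal X,\mathcal Y$ be $T$-spaces, with all composition factors of $\mathcal Y$ isomorphic. Suppose a nonzero $z\in\mathcal X\otimes\mathcal Y$ is killed by a nonzero $\Lambda\in D_0[T]$. Then there is a basis norm on $\mathcal Y$ with $\nu(T'y)\le\nu(y)$ for all $y$. Here $T'=\sigma$ if $T=\sigma$, and otherwise $T'$ is a suitable element of $T+\sum_{i\le t}\mathbb U\delta_i$.*

*Proof.* Using composition series, $z$ yields a nonzero element, killed by $\Lambda$, in a tensor product of two simple factors. For fixed $T'$, the conclusion is preserved by extensions: lift a basis of the quotient and add a large constant to its weights. So we may assume that $\mathcal X$ and $\mathcal Y$ are simple.

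Choose $0\neq x_0\in\mathcal X$, and let $P=T^n+q_1T^{n-1}+\dots+q_n$ be its minimal polynomial. Define its *slope* by $s(P)=\max_i\deg(q_i)/i$.

Let $\theta\ge s(P)$ be rational, and positive if $T$ is a derivation. The basis norm $\nu_0$ giving $T^ix_0$ weight $i\theta$, for $0\le i<n$, satisfies
$$\nu_0(Tx)\le\nu_0(x)+\theta.\tag{2}$$
Choose $P'$ for $\mathcal Y$ in the same way.

**Case 1: $T$ is a derivation.** Let $\theta>0$ be rational with $\theta\ge s(P),s(P')$, and let $1/\varepsilon$ be its denominator. Give $T$ degree $\theta$. Then $\mathrm{gr}\,Q[T]=\mathbb K[\tau]$ is commutative, so
$$\deg[f,b]\le\deg f+\deg b-\varepsilon\qquad(f,b\in Q[T]).$$
Bars denote leading symbols. The polynomials $\bar P,\bar P'$ are monic in $\tau$, and $\mathrm{gr}_{\nu_0}\mathcal X=\mathbb K[\tau]/(\bar P)$.

*Claim. Both $\bar P$ and $\bar P'$ are powers of the same polynomial $\tau-\sum c_i\xi_i$, with $c_i\in\mathbb U$. If $\theta\ne1$, all $c_i$ are zero.*

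Let $g$ be a monic irreducible factor of $\bar P$ over $\mathbb U(\xi)$, and write $\bar P=g^eh$ with $g\nmid h$. These factors are weighted homogeneous, so there are $b_0,f\in Q[T]$ with symbols $g^e$ and $h$. We construct a norm on $\mathcal X$ whose graded module is killed by $g^e$. Put
$$u_k(x)=\nu_0(f^kx)-k\deg f,\qquad \nu(x)=\lim_{k\to\infty}u_k(x).$$
The sequence is nonincreasing by (2). For $b\in Q[T]$, the identity $f^kb=\sum_i\binom ki(\mathrm{ad}f)^i(b)f^{k-i}$ gives
$$u_k(bx)\le\max_{0\le i\le k}\big(\deg b-i\varepsilon+u_{k-i}(x)\big).$$
As $k\to\infty$, the maximum over $i\ge1$ has upper limit at most $\deg b-\varepsilon+\nu(x)$. To see this, treat $i\le k/2$ and $i>k/2$ separately. Hence
$$\nu(bx)\le\deg b+\nu(x).\tag{3}$$
When $b=b_0$, the bound for the term $i=0$ also improves by $\varepsilon$. Indeed, $b_0f^kx=(b_0f)f^{k-1}x$, and the symbol $\bar P$ of $b_0f$ kills $\mathrm{gr}_{\nu_0}\mathcal X$. Thus
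$$\nu(b_0x)\le\deg b_0+\nu(x)-\varepsilon.\tag{4}$$

No power of $h$ is divisible by $\bar P$, so $\nu(x_0)=0$. By (3), the set $\{\nu=-\infty\}$ is a proper submodule, hence zero. Applying (3) to $q$ and $q^{-1}$ shows that $\nu$ is a norm. By (4), $g^e$ kills $\mathrm{gr}_\nu\mathcal X$.

Do the same for $\mathcal Y$ and any monic irreducible factor $g'$ of $\bar P'$. In the resulting space $G$ of (N2), we have $\bar z\ne0$ and
$$\bar\Lambda(\xi+\xi',\tau+\tau')\,\bar z=0.$$
Since $G$ is free over $\mathbb K\otimes\mathbb K'$, the element $\bar z$ stays nonzero over $\mathbb U(\xi,\xi')$. So $\bar\Lambda(\xi+\xi',\tau+\tau')$ is not a unit in
$$\mathbb U(\xi,\xi')[\tau,\tau']/\big(g(\xi,\tau)^e,\ g'(\xi',\tau')^{e'}\big).$$
Therefore there are roots $\lambda$ of $g(\xi,\cdot)$ and $\lambda'$ of $g'(\xi',\cdot)$ such that $\lambda+\lambda'$ is algebraic over $\mathbb U(\xi+\xi')$.

The derivation $\partial/\partial\xi_i-\partial/\partial\xi'_i$ kills every element algebraic over that field. Hence
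$$\frac{\partial\lambda}{\partial\xi_i}=\frac{\partial\lambda'}{\partial\xi'_i}=:c_i\in\mathbb U(\xi)^{\rm alg}\cap\mathbb U(\xi')^{\rm alg}=\mathbb U .$$
Euler's identity for the weighted homogeneous polynomials $g,g'$ gives $\theta\lambda=\sum c_i\xi_i$ and $\theta\lambda'=\sum c_i\xi_i'$. Differentiating gives $\theta c_i=c_i$. Since the pair $g,g'$ was arbitrary, the claim follows.

Now put $s=\max(s(P),s(P'))$. If $s>0$ and we take $\theta=s$, then one of $\bar P,\bar P'$ is not a power of $\tau$. So the claim implies
$$s\le0\quad\text{or}\quad s=1.\tag{5}$$
Apply the claim with $\theta=1$, and put $T'=T-\sum c_i\delta_i$. Rewritten as polynomials in $T'$, both $P$ and $P'$ have slope $<1$. By (5) applied to $T'$, their slopes are $\le0$. If $y_0$ is the chosen generator of $\mathcal Y$, the basis norm giving weight zero to the basis vectors $T'^iy_0$ is as required.

**Case 2: $T=\sigma$.** Take $\theta=s(P)$, which is finite because $\sigma$ is injective. Put
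$$\nu(x)=\lim_k\big(\nu_0(\sigma^kx)-k\theta\big).$$
The semilinear operator $\bar\sigma$ of degree $\theta$ on $\mathrm{gr}_{\nu_0}\mathcal X$ satisfies $\bar\sigma^n\bar x_0\ne0$, by the definition of the slope. Since this module is free of rank $n$, the operator $\bar\sigma$ is not nilpotent. So $\nu$ is not identically $-\infty$.

Simplicity again shows that $\nu$ is a norm, and now $\nu(\sigma x)=\nu(x)+\theta$ exactly. Construct such a norm on $\mathcal Y$ too, with $\theta'=s(P')$.

On the bigraded space $G$, the operator $\bar\sigma$ is injective of bidegree $(\theta,\theta')$. Write $\Lambda=\sum a_k\sigma^k$. The leading part of $\Lambda z=0$ is a relation
$$\sum_{k\in I}\bar a_k(\xi+\xi')\,\bar\sigma^k\bar z=0,$$
with $I\neq\emptyset$ and each $\bar a_k\ne0$.

Let $z_0$ be the nonzero component of $\bar z$ of least second degree, say $r$. The component of least second degree in the $k$-th summand is $\bar a_k(\xi)\bar\sigma^kz_0\ne0$, and it has second degree $r+k\theta'$. If $\theta'\ne0$, these degrees are distinct and the sum cannot vanish. So $\theta'=0$, and (2) for $\mathcal Y$ is the conclusion. ∎

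## 4. Rigidity of tensor products

We use the following theorem.

**Gabber's theorem** [2]. *Let $M$ be a f.g. module over an $\mathbb N$-filtered ring whose associated graded ring is a commutative Noetherian $\mathbb Q$-algebra. For a good filtration on $M$, the radical of $\mathrm{Ann}(\mathrm{gr}\,M)$ is closed under the Poisson bracket.*

Two further observations allow us to apply §3.

**Normalisation.** Suppose we are given finitely many f.g. $D$-modules of dimension $\le t$. After a generic $\mathbb Q$-linear change of $\Delta$, the space $\xi_1=\dots=\xi_t=0$ meets their characteristic varieties at most in $0$. Good filtrations of their subquotients are then also good over $D_0$. So each subquotient is f.g. over $D_0$, and has dimension $<t$ if it is $D_0$-torsion.

In any $D$-module, the $D_0$-torsion is a $D$-submodule, because $[\delta_j,D_0]\subseteq D_0$. Any $D$-module of dimension $<t$ is $D_0$-torsion.

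**Composition factors.** Let $Y$ be a $D$-module of finite rank over $D_0$, and put $\mathcal Y=Q\otimes_{D_0}Y$. The derivations extend to $\mathcal Y$, and so does $\sigma$ if it acts on $Y$. Let $T$ be $\sigma$ or some $\delta_j$ with $j>t$. Then:

$(*)$ *If $\mathcal Y$ has no nonzero proper $Q[T]$-submodule stable under $\Delta$, all its $Q[T]$-composition factors are isomorphic.*

Indeed, if $\mathcal S$ is a $Q[T]$-submodule, then so is $\mathcal S+\delta_k\mathcal S$, and $\delta_k$ induces a $Q[T]$-linear surjection $\mathcal S\to(\mathcal S+\delta_k\mathcal S)/\mathcal S$. So the largest submodule whose factors are all isomorphic to a given simple submodule is $\Delta$-stable.

**Proposition 4.1.** *Let $X,Y$ be $D$-modules all of whose nonzero submodules have dimension $t$. Suppose $X\otimes Y$ has a nonzero submodule of dimension $\le t$. Then $Y$ has a nonzero $E$-finite submodule, for some involutive $E$ of dimension $m-t$.*

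*Proof.* Choose a critical $Z\subseteq X\otimes Y$ of dimension $\le t$. We may assume $X$ and $Y$ are f.g. By Lemmas 2.2(1) and 2.1(2), a nonzero cyclic submodule $Dz\subseteq Z$ embeds in $Y$.

Filtering $X$ and $Y$ by Lemma 2.1(4) gives a nonzero image of $z$ in $X'\otimes Y'$, where $X',Y'$ are critical of dimension $t$. The same two lemmas embed $Dz$ in $Y'$. So it suffices to show that $Y'$ is $E$-finite. We therefore assume that $X$ and $Y$ are critical, and prove that $Y$ is $E$-finite.

Normalise for $X$, $Y$ and $Dz$. Then $X,Y$ are f.g. and torsion-free over $D_0$, so they embed in $\mathcal X=Q\otimes_{D_0}X$ and $\mathcal Y$. Every proper quotient of $Y$ is $D_0$-torsion, so $(*)$ applies to each $\delta_j$ with $j>t$. Since $Dz$ has finite rank, $z$ is killed by a nonzero element of $D_0[\delta_j]$.

Proposition 3.1 and (N1) now give derivations
$$\eta_j\in\delta_j+\sum_{i\le t}\mathbb U\delta_i\qquad(t<j\le m)$$
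such that $Y$ is $\mathbb U\eta_j$-finite for each $j$. Let $E$ be their span. Then $\mathrm{Ch}(Y)\subseteq E^\perp$, and equality holds by dimension.

By Gabber's theorem, the symbol of $[\eta_i,\eta_j]$ vanishes on $E^\perp$. Hence
$$[\eta_i,\eta_j]\in E\cap\sum_{k\le t}\mathbb U\delta_k=0.$$
So $E$ is involutive. The $\eta_j$ commute and are separately locally finite on $Y$, so $Y$ is $E$-finite. ∎

**Theorem 4.2.** *Let $X$ be a $d$-pure $R$-module and let $Y$ be critical of level $d$. Suppose $X\otimes Y$ contains a nonzero element $z$ of level $\le d$. Then there is a system $\Gamma$ of level $d$ such that $N^\Gamma\ne0$ for every nonzero submodule $N\subseteq Y$.*

*Proof.* We may take $X$ f.g. By Lemma 2.1(4), we may then replace it by a critical factor of level $\ge d$. Lemma 2.2(1) shows that this level is $d$.

Put $t=\lfloor d/2\rfloor$. By Lemma 2.1(6) and Proposition 4.1, $Y$ contains a critical $E$-finite $D$-module $S$, with $E$ involutive of dimension $m-t$. In the differential case every nonzero $N$ meets $S$, and Lemma 2.2(2) finishes the proof. From now on we are in the $\sigma$-case.

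*Step 1. Every nonzero $R$-submodule $N\subseteq Y$ contains a nonzero $E$-finite $D$-submodule.*

The $R$-module $Y_1=\sum_{k\in\mathbb Z}\sigma^kS$ meets $N$. Let $Y_2=\bigoplus_{k\in I}\sigma^kS$ be a maximal direct subsum. Each $\sigma^kS$ is critical over $D$ and meets $Y_2$, so $\dim Y_1/Y_2<t$. By Lemma 2.1(6), $N\cap Y_2\ne0$.

Choose $y\neq0$ in this intersection with minimal support. Then $Dy$ projects injectively to some $\sigma^kS$. So $\sigma^{-k}(Dy)\subseteq N$ embeds in $S$, which proves Step 1.

If $d=2t+1$, take $\Gamma=E$ and apply Lemma 2.2(2). From now on $d=2t$, so $X$, $Y$ and $Rz$ have finite $e_t$.

*Step 2. There is a nonzero f.g. $D$-submodule $V\subseteq Y$ with $\sigma V\subseteq V$.*

Let $Y_0$ be a f.g. $D$-submodule generating $Y$ over $R$. Put
$$Y_{\le k}=\sum_{i\le k}\sigma^iY_0,\qquad Y'=\bigcap_{k\in\mathbb Z}Y_{\le k}.$$
Suppose $Y'=0$. Then the submodules $X\otimes Y_{\le k}$ induce a separated, exhaustive filtration of $Rz$, which is shifted by $\sigma$. So all its factors are nonzero. Each factor lies in $X\otimes(Y_{\le k}/Y_{\le k-1})$, and therefore has dimension $\ge t$ by Lemma 2.2(1) for $D$. This contradicts $e_t(Rz)<\infty$.

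Thus $Y'$ is a nonzero $R$-submodule of $Y_{\le0}$. The ring $D[\sigma^{-1}]$ is Noetherian, so $Y'=\sum_{i\le0}\sigma^iV_0$ for some f.g. $D$-module $V_0$. For large $k$, the module $V=\sum_{-k\le i\le0}\sigma^iV_0$ contains $\sigma V_0$. Hence $\sigma V\subseteq V$.

*Step 3. The operator $\sigma$ is locally finite on $V$.*

Choose f.g. $D$-submodules of $X$, $Y$ and $Rz$ having full multiplicity $e_t$, the second containing $V$. Normalise for these three. The corresponding quotients have dimension $<t$. It follows that $X,Y,Rz$ have finite rank over $D_0$. The torsion submodules of $X$ and $Y$ have dimension $<t$, so they vanish.

Proper $R$-quotients of $Y$ have dimension $<t$, so $(*)$ applies with $T=\sigma$. Also, $z$ is killed by a nonzero element of $D_0[\sigma]$. By Proposition 3.1 and (N1), $V$ is a union of finite-dimensional $\sigma$-stable subspaces. In particular $\sigma V=V$, so $V$ is an $R$-submodule.

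*Step 4. Conclusion.*

By Step 1, $\mathrm{Ch}(V)$ contains $E^\perp$. It therefore contains every $(\sigma^kE\sigma^{-k})^\perp$. These are $t$-dimensional components of $\mathrm{Ch}(V)$, so the orbit of $E$ is finite, say of size $n$. Put $\Gamma=E\cup\{\sigma^n\}$.

Given $N\neq0$, Step 1 provides a nonzero finite-dimensional $E$-stable space $W\subseteq N\cap V$. The space $\sum_{k\ge0}\sigma^{nk}W$ is finite-dimensional and $\Gamma$-stable. Apply Lemma 2.2(2). ∎

## 5. Differentials and forking

We recall the basic model theory [4, Ch. 5], [6], [11]. Both theories are supersimple and eliminate imaginaries. Closed fields are the small algebraically closed subfields stable under the operators, including $\sigma^{-1}$. Independence of closed fields is algebraic independence. Every small extension, as a field with operators, of a closed field $K$ embeds in $\mathbb U$ over $K$.

For closed $L$, we write $\mathrm{Cb}(a/L)$ for the least closed $C\subseteq L$ with $a\downarrow_CL$. It is algebraic over any infinite Morley sequence in $\mathrm{tp}(a/L)$. If $a$ is finite, it is the algebraic closure of a finite tuple.

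For closed $K$, the space of Kähler differentials $\Omega_K=\Omega_{\mathbb U/K}$ is an $R$-module, with
$$\delta(u\,\mathrm dv)=\delta u\,\mathrm dv+u\,\mathrm d\delta v,\qquad \sigma(u\,\mathrm dv)=\sigma u\,\mathrm d\sigma v.$$
Let $\Omega(a/K)$ be the submodule generated by $\mathrm da$. It is the $\mathbb U$-span of $\mathrm dA$, where $A=\mathrm{acl}(Ka)$, and it is isomorphic to $\mathbb U\otimes_A\Omega_{A/K}$.

In characteristic zero, algebraic independence is equivalent to linear independence of differentials. So for closed $B\supseteq K$,
$$\ker(\Omega_K\to\Omega_B)=\Omega(B/K),\qquad a\downarrow_KB\iff\Omega(a/K)\cap\Omega(B/K)=0.\tag{6}$$

For finite $a$, define $\ell(a/K)=\ell(\Omega(a/K))$. The following properties are immediate.

* The level of a tuple is the maximum of the levels of its coordinates.
* If $b\in\mathrm{acl}(Ka)$, then $\ell(b/K)\le\ell(a/K)$.
* We have $\ell(a/B)\le\ell(a/K)$, with equality if $a\downarrow_KB$.
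* The closed fields between $K$ and $\mathrm{acl}(Ka)$ satisfy the ascending chain condition, because $\Omega(a/K)$ is Noetherian.

Moreover, *if $\Omega(a/K)$ is critical, then $\mathrm{tp}(a/K)$ is regular.* By (6), its forking extensions have smaller level, and it is orthogonal to every type of smaller level.

**Lemma 5.1.** *Let $F=\mathbb U^\Gamma$ be a standard field of level $d$ defined over $K$, and let $f\in F$. Then $\ell(f/K)\le d$, with equality exactly when $f$ is generic in $F$ over $K$. In that case $\Omega(f/K)$ is critical. In the differential case it is then isomorphic to $D/DE$.*

*Proof.* After reordering $\Delta$, the space $E$ has a basis $\eta_j\in\delta_j+\sum_{i\le t}\mathbb U\delta_i$, for $j>t$. By involutivity these derivations commute. The ordered monomials in $\delta_1,\dots,\delta_t,\eta_{t+1},\dots,\eta_m$ form a basis of $D$. Hence $\mathrm{gr}(D/DE)$ is the coordinate ring of $E^\perp$. So every nonzero submodule of $D/DE$ has characteristic variety $E^\perp$ and multiplicity one.

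Let $I\subseteq R$ be the left ideal generated by $E$, together with $\sigma^n-1$ if $\sigma^n\in\Gamma$. We check that $R/I$ is critical of level $d$. This is now clear in the differential case. There are two other cases.

* If $R/I=\bigoplus_{k\in\mathbb Z}\sigma^k(D/DE)$, then $\mu_d(R/I)=1$. Every nonzero submodule has infinite $e_t$, since a nonzero vector has infinitely many translates with disjoint supports. Apply (1).
* If $R/I=\bigoplus_{0\le k<n}\sigma^k(D/DE)$, the characteristic variety of a nonzero $R$-submodule contains one, hence all, of the $n$ distinct conjugates of $E^\perp$. So the submodule has full multiplicity $n$.

Now $\Omega(f/K)$ is a quotient of $R/I$. So it has level $\le d$, with equality exactly when the quotient map is an isomorphism. Equality does occur: form $R/I$ with coefficients in $K$, and embed the fraction field of its symmetric algebra in $\mathbb U$.

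Recall that $f$ is generic if $f+g\downarrow_Kg$ for all $g\in F$ with $g\downarrow_Kf$. Suppose $f$ has level $d$. For such $g$, the element $f+g$ has level $d$ over $\mathrm{acl}(Kg)$. By criticality and (6), $f+g\downarrow_Kg$.

Conversely, let $g$ be generic, and choose $f\downarrow_K g$ of level $d$. Then $f+g$ has level $d$ and is independent of $f$. So $g$ has level $d$ over $\mathrm{acl}(Kf)$, and hence over $K$. ∎

The next lemma is the usual canonical base argument.

**Lemma 5.2.** *Let $H$ and $A'$ be closed fields containing the closed field $A$, with $A'\downarrow_AH$. Let $f$ be a finite tuple with $f\not\downarrow_{A'}H$. Then some $e\in H\setminus A$ has $\ell(e/A)\le\ell(f/A')$. If the coordinates of $f$ lie in standard fields of level $d$ defined over $A'$, then $e$ can also be taken $d$-internal over $A$.*

*Proof.* Since $A'f\not\downarrow_AH$, there is $e\in\mathrm{Cb}(A'f/H)\setminus A$. Let $(A_i'f_i)_i$ be a Morley sequence in $\mathrm{tp}(A'f/H)$, and put $A''=\mathrm{acl}(\bigcup_i A_i')$. Then $A''\downarrow_AH$, and $e\in\mathrm{acl}(A''f_1\dots f_k)$ for some $k$. Both assertions follow. ∎

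Say that $A$ is *$d$-closed in $H$* if no element of $H\setminus A$ has level $<d$ over $A$ or is $d$-internal over $A$. For closed $A'\supseteq A$ we have
$$A\text{ is $d$-closed in }H\ \text{ and }\ A'\downarrow_AH\quad\Longrightarrow\quad A'\text{ is $d$-closed in }\mathrm{acl}(A'H).\tag{7}$$
Indeed, an element $c\in\mathrm{acl}(A'H)\setminus A'$ of level $<d$ contradicts Lemma 5.2. If instead $c$ is $d$-internal over $A'$, choose the witnesses $A'',f$ with $A''\downarrow_{A'}H$. Then $f\not\downarrow_{A''}H$, and Lemma 5.2 again gives a contradiction.

## 6. Fields of definition of submodules

An $R$-module is *defined over* a closed field $A$ if it is given as $M=\mathbb U\otimes_AM_A$, with $M_A$ stable under the operators. Then $\mathrm{Aut}(\mathbb U/A)$ acts through the first factor. It permutes the submodules of $M$ and preserves levels. A subspace is defined over $H\supseteq A$ if it is spanned by vectors in $H\otimes_AM_A$.

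Given a subspace $N\subseteq M$, choose a basis $(e_i)$ of $M_A$ and a subfamily $(e_j)_{j\in J}$ which is a basis modulo $N$. Then $N$ has a unique basis of the form
$$n_i=e_i-\sum_{j\in J}c_{ij}e_j\qquad(i\notin J).\tag{8}$$
An automorphism over $A$ preserves $N$ exactly when it fixes all $c_{ij}$. So for closed $H\supseteq A$, the following are equivalent: $N$ is defined over $H$; $N$ is $\mathrm{Aut}(\mathbb U/H)$-invariant; all $c_{ij}$ lie in $H$.

**Proposition 6.1.** *Let $A$ be $d$-closed in $H$, and let $M$ be a f.g. $R$-module of level $\le d$ defined over $A$. Then every $d$-saturated submodule $N$ defined over $H$ is defined over $A$.*

*Proof.* By Lemma 2.1(4) with $d=0$, the module $M$ has a finite filtration with critical factors. After conjugating over $A$, this filtration is defined over a closed $A'\supseteq A$ with $A'\downarrow_AH$. By (7), and because $A'\cap H=A$, we may replace $A,H$ by $A',\mathrm{acl}(A'H)$. So assume the filtration is defined over $A$, and induct on its length.

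*Reduction.* Let $S$ be the first nonzero term of the filtration, and let $P$ be the $d$-saturation of $N+S$. Induction in $M/S$ shows that $P$ is defined over $A$. If $S\subseteq N$, then $N=P$ and we are done.

Otherwise, by Lemma 2.1(2,3), $S$ has level $d$ and embeds in $P/N$, and $P/N$ is critical. Replace $M$ by $P$. Then factor out the intersection of all $A$-conjugates of $N$, which is defined over $A$. We have arranged that:

* for every $A$-conjugate $N'$ of $N$, the quotient $M/N'$ is critical of level $d$ and contains $S$;
* the intersection of these conjugates is zero.

Form (8) in this module, and suppose for a contradiction that some coefficient $c=c_{i_0j_0}$ lies in $H\setminus A$.

*Differentiating $N$.* Define $\nabla:M\to\Omega_A\otimes M$ by $\nabla(ue)=\mathrm du\otimes e$, for $u\in\mathbb U$ and $e\in M_A$. This map commutes with the operators, and $\nabla(ux)=\mathrm du\otimes x+u\nabla x$.

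Let $X$ be the quotient of $\Omega_A$ by its elements of level $<d$. Then $X$ is $d$-pure, and $\nabla$ induces an $R$-linear map
$$\kappa:N\to X\otimes(M/N),\qquad \kappa(n_i)=-\sum_j\mathrm dc_{ij}\otimes e_j .$$
Since $A$ is $d$-closed in $H$, the image of $\mathrm dc$ in $X$ is nonzero. So $\kappa\ne0$, and its image has level $\le d$.

Theorem 4.2 now gives a system $\Gamma$ of level $d$ such that every nonzero submodule of $S$ has a nonzero $\Gamma$-invariant vector. This property survives conjugating $\Gamma$ over $A$. By Lemma 2.1(2), it also holds with any $M/N'$ in place of $S$.

Choose a maximal $\mathbb U$-independent family $(v_k)$ in $M^\Gamma$. It is countable, because $\dim_{\mathbb U}M$ is countable. Every element of $M^\Gamma$ is a linear combination of the $v_k$ with coefficients in $F=\mathbb U^\Gamma$. Conjugating these data over $A$, we may assume that $\Gamma$ and all $v_k$ are defined over a closed $A'\supseteq A$ with $A'\downarrow_AH$.

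*Invariant vectors determine $N$.* We claim that $N^\Gamma\not\subseteq N'$ for each conjugate $N'\ne N$.

Criticality of $M/N$ gives $N\not\subseteq N'$. Consider the intersections of $N$ with finitely many conjugates. By Lemma 2.1(5), there is one, $W$, which is minimal subject to $W\not\subseteq N'$.

Let $N''$ be any conjugate. If $W\not\subseteq N''$, minimality gives $W\cap N''\subseteq N'$. The critical module $W/(W\cap N'')$ then maps onto $W/(W\cap N')$, which has level $d$. So $W\cap N'=W\cap N''$. Thus $W\cap N'\subseteq N''$ in every case, and hence $W\cap N'=0$.

So $W$ embeds in $M/N'$ and has a nonzero $\Gamma$-invariant vector. This vector lies in $N\setminus N'$, which proves the claim.

*Conclusion.* Choose countably many vectors of $N^\Gamma$ with the same $\mathbb U$-span as $N^\Gamma$. Let $F_0\subseteq F$ be the set of their coordinates with respect to $(v_k)$.

An automorphism fixing $A'F_0$ sends $N$ to a conjugate containing $N^\Gamma$. By the claim it preserves $N$, so it fixes $c$. Thus $c\in\mathrm{dcl}(A'F_0)$, and $c$ is $d$-internal over $A$. This contradicts the assumption that $A$ is $d$-closed in $H$. ∎

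## 7. The main theorems

### Proof of Theorem B

Put $B=\mathrm{acl}(K,\mathrm{Cb}(a/L))$ and $H=\mathrm{acl}(Ba)$. The field $B$ is algebraic over $K$ and finitely many $K$-conjugates of $a$. So $\Omega(H/K)$ is f.g. of level $\le d$. Since $H\cap L=B$, the hypothesis gives
$$c\in H\ \text{ and }\ \ell(c/B)<d\quad\Longrightarrow\quad c\in B.\tag{9}$$

Starting from $\mathrm{acl}(Ka)$, build a chain of the required kind inside $H$ for as long as it can be properly extended. By the ascending chain condition it stops at a field $A$, which is $d$-closed in $H$. We must show that $A=H$.

Put $M=\Omega(A/K)$ and $N=M\cap\Omega(B/K)$, and let $\bar N$ be the $d$-saturation of $N$ in $M$. The module $M$ is defined over $A$, and $\bar N$ is $\mathrm{Aut}(\mathbb U/H)$-invariant. By Proposition 6.1, $\bar N$ is defined over $A$. It therefore contains every $A$-conjugate of $N$.

Let $C=\mathrm{acl}(K,\mathrm{Cb}(B/A))\subseteq A$, and let $(B_i)$ be a Morley sequence in $\mathrm{tp}(B/A)$. Then $C\subseteq\mathrm{acl}(\bigcup_i B_i)$. The images of the spaces $\Omega(B_i/K)$ in $\Omega_A=\Omega_K/M$ form a direct sum, since the $B_i$ are independent over $A$. Consequently
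$$\Omega(C/K)\subseteq M\cap\sum_i\Omega(B_i/K)=\sum_i\big(M\cap\Omega(B_i/K)\big)\subseteq\bar N.$$

So for each $c\in C$, the module $\Omega(c/B)$ embeds in $\bar N/N$, which has level $<d$. By (9), $C\subseteq B$.

Finally, $a\downarrow_CB$ and $a\downarrow_BL$, so $a\downarrow_CL$. Hence $B\subseteq C\subseteq A$, and $A=H$. ∎

### Proof of Theorem A

Let $p\in S(K)$ be regular. For small $A\supseteq K$, the condition $c\in\mathrm{cl}_p(A)$ means that for all $C\supseteq A$ and all $x\models p$,
$$x\downarrow_KC\quad\Longrightarrow\quad x\downarrow_KCc.$$
Thus $\mathrm{cl}_p(A)$ is algebraically closed, and $\mathrm{cl}_p$ is monotone and transitive. For $A\subseteq A'$ we also have
$$c\in\mathrm{cl}_p(A')\ \text{ and }\ c\downarrow_AA'\quad\Longrightarrow\quad c\in\mathrm{cl}_p(A).\tag{10}$$
To see this, take $C,x$ with $x\downarrow_KC$, and conjugate over $Ac$ so that $Cx\downarrow_{Ac}A'$. Then $Cxc\downarrow_AA'$. So $x\downarrow_KCA'$, and hence $x\downarrow_KCc$.

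Let $d$ be least such that $p$ is nonorthogonal to a type of level $d$. Assume that $p$ is orthogonal to all generic types of standard fields of level $d$. We prove that $p$ is locally modular.

Let $A\supseteq K$ be closed. Every element of level $<d$ over $A$ lies in $\mathrm{cl}_p(A)$. By Lemma 5.1, so does every element of a standard field of level $d$ defined over $A$. By (10), so does every element that is $d$-internal over $A$.

For $x\models p$, Lemma 5.2 gives $x'\in\mathrm{acl}(Kx)\setminus K$ with $\ell(x'/K)\le d$. Every extension of $\mathrm{tp}(x/Kx')$ is a forking extension of $p$. So $x\in\mathrm{cl}_p(Kx')$, by regularity. Therefore, for each finite tuple $a$ of realisations of $p$, there is a finite tuple $a'\in\mathrm{acl}(Ka)$ with
$$\ell(a'/K)\le d,\qquad a\in\mathrm{cl}_p(Ka').$$

Let $B\supseteq K$ be any small set. By local character, choose a closed field $L$ with $B\subseteq L\subseteq\mathrm{cl}_p(B)$ and $a\downarrow_L\mathrm{cl}_p(B)$. An element of $\mathrm{acl}(La')$ of level $<d$ over $L$ lies in $\mathrm{cl}_p(L)=\mathrm{cl}_p(B)$, and hence in $L$. So Theorem B applies to $a'$ and $L$. It gives
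$$C:=\mathrm{acl}(K,\mathrm{Cb}(a'/L))\subseteq\mathrm{cl}_p(Ka')\subseteq\mathrm{cl}_p(Ka).$$

Let $(a_ia_i')_i$ be a Morley sequence in $\mathrm{tp}(aa'/L)$. Then
$$\mathrm{Cb}(a/L)\subseteq\mathrm{acl}((a_i)_i)\subseteq\mathrm{cl}_p(C,(a_i')_i),\qquad (a_i')_i\downarrow_CL.$$
By (10), $\mathrm{Cb}(a/L)\subseteq\mathrm{cl}_p(C)\subseteq\mathrm{cl}_p(Ka)$. We conclude that
$$a\downarrow_{\mathrm{cl}_p(Ka)\cap\mathrm{cl}_p(B)}\mathrm{cl}_p(B).$$
Taking $B=Ab$ gives local modularity. ∎

### Two consequences

**Corollary 7.1.** *In $\mathrm{DCF}_{0,m}$, sending $E$ to the generic type of $C_E$ gives a bijection between involutive subspaces of $\mathbb U\Delta$ and nonorthogonality classes of regular types that are not locally modular.*

*Proof.* Let $q$ be the generic type of $C_E$ over $K$. It is regular by Lemma 5.1. To see that it is not locally modular, take independent realisations $u,v,s$, and put $a=(s,us+v)$ and $b=(u,v)$.

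Let $C=\mathrm{cl}_q(Ka)\cap\mathrm{cl}_q(Kb)$. Since $s\notin\mathrm{cl}_q(Kb)$, the Zariski locus of $a$ over $\mathrm{acl}(Cb)$ is the line $y=ux+v$. If $a\downarrow_Cb$, this line is defined over $C$, so $u\in\mathrm{cl}_q(Ka)$. This is impossible, because $u\downarrow_Ka$.

Surjectivity is Theorem A. Suppose the generic types of $C_E$ and $C_{E'}$ are nonorthogonal. By (6) and Lemma 5.1, the modules $D/DE$ and $D/DE'$ have isomorphic nonzero submodules. Comparing characteristic varieties gives $E=E'$. ∎

**Corollary 7.2.** *Let $m\ge2$, and let $\Phi(u)$ be a differential polynomial over a closed field $K$, of order $r\ge2$, involving only $\delta_2,\dots,\delta_m$. In $\mathrm{DCF}_{0,m}$, the generic type of $\delta_1u=\Phi(u)$ is regular and locally modular.*

*Proof.* A generic solution $u$ is differentially transcendental for $\delta_2,\dots,\delta_m$. So $M=\Omega(u/K)$ is free on $\mathrm du$ over $\mathbb U[\delta_2,\dots,\delta_m]$. Measure order in this ring.

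A nonzero derivation $\sum c_i\delta_i$ raises the order of every nonzero vector by $r$ if $c_1\ne0$, and by $1$ otherwise. Hence $M$ has dimension $m-1$, and its proper quotients have smaller dimension. So $M$ is critical and the type is regular. Also, $M$ has no nonzero $E$-finite submodule when $E\ne0$.

If the type were not locally modular, Theorem A and (6) would give isomorphic nonzero submodules of $M$ and some $D/DE$. Comparing dimensions gives $\dim E=1$. But $D/DE$ is $E$-finite, since its order filtration is $E$-stable. This is a contradiction. ∎

Corollary 7.2 recovers Süer's result for the heat equation. It also applies to nonlinear equations, such as the KdV equation $\delta_1u=\delta_2^3u+6u\,\delta_2u$.

## References

1. R. F. Bustamante Medina, *Zilber's dichotomy for differentially closed fields with an automorphism*, arXiv:2006.12673.
2. O. Gabber, *The integrability of the characteristic variety*, Amer. J. Math. 103 (1981).
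3. P. Kowalski, *A minimal type of Morley rank $\omega$ in a partial differential field*, arXiv:2609.18730.
4. O. León Sánchez, *Contributions to the model theory of partial differential fields*, PhD thesis, University of Waterloo, 2013, arXiv:1309.6330.
5. O. León Sánchez, *Zilber dichotomy for $\mathrm{DCF}_{0,m}$*, arXiv:2411.04801.
6. T. McGrail, *The model theory of differential fields with finitely many commuting derivations*, J. Symbolic Logic 65 (2000).
7. R. Moosa, A. Pillay and T. Scanlon, *Differential arcs and regular types in differential fields*, J. Reine Angew. Math. 620 (2008).
8. A. Pillay, *Geometric Stability Theory*, Oxford University Press, 1996.
9. A. Pillay and M. Ziegler, *Jet spaces of varieties over differential and difference fields*, Selecta Math. 9 (2003).
10. S. Süer, *On subgroups of the additive group in differentially closed fields*, J. Symbolic Logic 77 (2012).
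11. F. O. Wagner, *Simple Theories*, Kluwer, 2000.
12. F. O. Wagner, *Some remarks on one-basedness*, J. Symbolic Logic 69 (2004). (Background on the closure operators used in §§5 and 7.)
13. J. Johnson, *Kähler differentials and differential algebra*, Ann. of Math. 89 (1969).
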